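\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{example}[subsection]{Example}
\newtheorem{construction}[subsection]{Construction}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\MUP}{\mathrm{MUP}}
\newcommand{\BU}{\mathrm{BU}}
\newcommand{\BSU}{\mathrm{BSU}}
\newcommand{\ku}{\mathrm{ku}}
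\newcommand{\bu}{\mathrm{bu}}
\newcommand{\GL}{\mathrm{GL}_1}
\newcommand{\gl}{\mathrm{gl}_1}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\pic}{pic}
\DeclareMathOperator{\CAlg}{CAlg}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ori}{Or}

\title[Multiplicative orientations of Lubin--Tate theory]{Multiplicative orientations of Lubin--Tate theory via unipotent group schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the $E_\infty$ complex orientations of Morava $E$-theory at every height, at every prime, and over every perfect residue field. Up to homotopy they correspond to the normalized coordinates on the formal group over the residue field, and every $H_\infty$ orientation has a unique $E_\infty$ refinement. At the prime $2$, each of them refines uniquely to an $E_\infty$ Real orientation. Both results come from a vanishing line for the obstructions to trivializing a multiplicative twist of $E$-theory over an infinite loop space with even Morava $K$-theory.
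\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
A twist of a commutative ring spectrum $R$ is a map $f$ from a space $B$ to the space $\Pic(R)$ of invertible $R$-modules, whose unit component is $B\GL R$. If $f$ is an infinite loop map, then the pullback of the universal $R$-line bundle is a commutative parametrized ring spectrum, and the Thom spectrum $Mf$ is a commutative $R$-algebra. This formalism is available $\infty$-categorically~\cite{ABG} and, for twists in $B\GL R$, on the point-set level through the work of Hebestreit, Sagave, and Schlichtkrull~\cite{HSS}. The first question about such a multiplicative twist is whether it is trivial, and in how many ways. Its trivializations are the \emph{$E_\infty$ orientations}, that is, the maps of commutative $R$-algebras $Mf\to R$. For $K$-theory they can be built from operator algebras~\cite{Joa,HeS}, and for topological modular forms from $p$-adic modular forms~\cite{AHR}. Neither method is available above chromatic height two.

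The basic test case is the complex $J$-homomorphism, viewed as a twist of a Lubin--Tate theory $E$ of height $n$. Here one asks for the $E_\infty$ maps $\MU\to E$. The $H_\infty$ maps are understood through the work of Ando~\cite{And}, Ando--Hopkins--Strickland~\cite{AHS04}, and Zhu~\cite{Zhu}, and Chadwick and Mandell~\cite{CM} constructed $E_2$ maps. Hopkins and Lawson~\cite{HL} set up an obstruction theory for $E_\infty$ maps whose first step is Ando's criterion. The problem was solved for $n=1$ by Walker and M\"ollers~\cite{Wal,Moe} and for $n\le 2$ by Balderrama~\cite{Bal} and Senger~\cite{Sen}. At arbitrary height, Burklund, Schlank, and Yuan~\cite{BSY} deduced from their chromatic Nullstellensatz that an $E_\infty$ orientation exists if the residue field is algebraically closed. To our knowledge, for $n\geq 3$ neither the classification nor the existence for the usual Morava $E$-theories over finite fields has been established.

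The aim of this paper is to solve the problem at all heights, together with its Real analogue at the prime $2$. Our starting point is the cofreeness theorem of~\cite{BSY}. It allows us to view the cochain complexes computing the obstruction groups as the rational points of complexes of unipotent group schemes, one for each homotopy group $\pi_{2t}E$. The new observation is that the Lie algebra of the $t$-th complex controls the $(t+1)$-st complex. This leads to a vanishing line that is independent of the height.

\subsection{Complex orientations}
Let $k$ be a perfect field of characteristic $p$, let $\Gamma$ be a one-dimensional formal group of finite height $n$ over $k$, and let $E=E(k,\Gamma)$ be the associated Lubin--Tate theory with its $E_\infty$ structure~\cite{GH}. A \emph{coordinate} on $\Gamma$ is a generator of the ideal $I$ of functions vanishing at the origin. With $\omega=I/I^2$, a \emph{normalized coordinate} is an element of $I\otimes\omega^{-1}$ that maps to $1\in\omega\otimes\omega^{-1}$, or equivalently a coordinate up to a scalar. By reduction to the residue field, a complex orientation $\MU\to E$ determines a normalized coordinate on $\Gamma$, and an orientation by periodic complex bordism $\MUP$ determines a coordinate.

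\begin{theorem}\label{thm:complex}
For all $p$, $n$, $k$, and $\Gamma$, reduction to the residue field gives bijections
\begin{align*}
\pi_0\CAlg(\MUP,E)&\longrightarrow\{\text{coordinates on }\Gamma\},\\
\pi_0\CAlg(\MU,E)&\longrightarrow\{\text{normalized coordinates on }\Gamma\},
\end{align*}
and all components of these spaces of $E_\infty$ maps are simply connected. Every $H_\infty$ map $\MU\to E$ or $\MUP\to E$ refines to an $E_\infty$ map, uniquely up to homotopy.
\end{theorem}

In particular, every Morava $E$-theory is a commutative $\MU$-algebra.

\subsection{Multiplicative twists and Thom spectra}
Complex vector bundles play only a small role in the proof. Let $X$ be a connective spectrum with underlying space $B=\Omega^\infty X$, and let $f\colon X\to\pic(E)$ be a map to the Picard spectrum. We write $K$ for the $2$-periodic Morava $K$-theory of $E$, so that $\pi_0K=k$, and we set $K_0Mf=\pi_0(K\wedge_EMf)$.

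\begin{theorem}\label{thm:general}
Suppose that $K(n)_*B$ is concentrated in even degrees and that $\Omega^\infty f$ is nullhomotopic as a map of spaces. Then
\[\pi_0\CAlg_E(Mf,E)\longrightarrow\Alg_k(K_0Mf,k)\]
is surjective, and every $H_\infty$ orientation of $f$ refines to an $E_\infty$ orientation. The displayed map is bijective if the ring $K_0B$ is reduced or if $k$ is algebraically closed.
\end{theorem}

Injectivity can fail without the last hypothesis, see Remark~\ref{rem:sharp}. For $f=0$, the theorem classifies the multiplicative twists themselves. This may be compared with the classification of twists of $K$-theory over Eilenberg--Mac\,Lane spaces by Antieau, Gepner, and G\'omez~\cite{AGG}.

\begin{corollary}\label{cor:twists}
Let $B$ be a connected infinite loop space with $K(n)_*(\Omega B)$ concentrated in even degrees. If $K_0(\Omega B)$ is reduced or $k$ is algebraically closed, then the homotopy classes of infinite loop maps $B\to B\GL E$ correspond bijectively to the $k$-algebra maps $K_0(\Omega B)\to k$.
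\end{corollary}

\subsection{Real orientations and homotopy fixed points}
For $p=2$, the formal inverse of $\Gamma$ generates an action of $C_2$ on $E$. Hahn and Shi~\cite{HaS} proved that $E$ receives an equivariant map from the Real bordism spectrum $\MU_\bR$, and Quinn and Zhu~\cite{QZ} refined such orientations to $E_\rho$ maps, where $\rho$ is the regular representation. Our vanishing line is stronger than Theorem~\ref{thm:complex} requires, and the excess is what is needed to make Real orientations fully commutative.

\begin{theorem}\label{thm:real}
Let $p=2$. Then the forgetful map
\[\pi_0\bigl(\CAlg(\MU_\bR,E)^{hC_2}\bigr)\longrightarrow\pi_0\CAlg(\MU,E)\]
is a bijection, and the same holds for $\MUP_\bR$. Thus every normalized coordinate on $\Gamma$ is induced by a $C_2$-equivariant $E_\infty$ map $\MU_\bR\to E$, which is unique up to homotopy.
\end{theorem}

On commutative ring spectra, the norm of Hill, Hopkins, and Ravenel~\cite{HHR} is left adjoint to restriction. Hence the theorem has the following consequence.

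\begin{corollary}
Let $p=2$ and let $G\subset\Aut(k,\Gamma)$ be a finite subgroup containing the formal inverse. Then there are $G$-equivariant $E_\infty$ maps $N_{C_2}^G\MU_\bR\to E$, and their homotopy classes correspond bijectively to the normalized coordinates on $\Gamma$.
\end{corollary}

The orientations of Theorem~\ref{thm:complex} also descend along tame group actions at every prime.

\begin{theorem}\label{thm:tame}
Let $G\subset\Aut(k,\Gamma)$ be a finite subgroup such that the kernel of $G\to\Aut(k)$ has order prime to $p$. Then $\pi_0\CAlg(\MU,E^{hG})$ is in bijection with the set of $G$-invariant normalized coordinates on $\Gamma$, and this set is not empty.
\end{theorem}

For the Honda formal group over $\bF_{p^n}$ and $G=\bF_{p^n}^\times\rtimes\mathrm{Gal}(\bF_{p^n}/\bF_p)$, this shows that completed Johnson--Wilson theory is a commutative $\MU$-algebra.

\subsection{Organization}
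Section~\ref{sec:free} recalls the two results about free commutative $E$-algebras on which we rely and uses them to describe homotopy groups as points of group schemes. Section~\ref{sec:witt} is algebraic and bounds the cohomology of certain cosimplicial group schemes. In Section~\ref{sec:deloop} we show that this bound applies to double deloopings. Section~\ref{sec:vanishing} establishes the vanishing line and proves Theorems~\ref{thm:complex} and~\ref{thm:general}. The final Section~\ref{sec:equivariant} contains the proofs of Theorems~\ref{thm:real} and~\ref{thm:tame}.

\subsection{Notations and conventions}
We work with $\infty$-categories, and commutative means $E_\infty$. We write $\Map$ for mapping spaces, $\map$ for mapping spectra, and $\bu$ for the connected cover of $\ku$. Group actions are Borel actions unless we say otherwise. All $E$-modules are taken to be $K(n)$-local, and their sums, colimits, and tensor products are formed $K(n)$-locally. This applies in particular to Thom spectra and to the module $E[Z]=L_{K(n)}(E\wedge Z_+)$ associated with a space $Z$. It does not affect maps into $E$.

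A spectrum is $j$-connective if its homotopy groups vanish below degree $j$. The \emph{layers} of a tower $\dots\to T_2\to T_1\to T_0=0$ of spectra are the fibers of its maps. If all layers are $j$-connective, then so is the limit. Indeed, the groups $\pi_jT_r$ form a surjective system, so this follows from the Milnor sequence. We also apply this to towers of surjections of cochain complexes.

\section{Free algebras and their points}\label{sec:free}
In this section we collect what we need about free commutative $E$-algebras. We write $\fm\subset\pi_0E$ for the maximal ideal and fix a unit $u\in\pi_2E$, which we use to identify groups whose degrees differ by an even number.

\subsection{Even modules}
Let $K$ be an associative $E$-algebra with $K_*=\pi_*E/\fm=k[u^{\pm1}]$. For an $E$-module $M$ we set $K_*M=\pi_*(K\wedge_EM)$, and for a space $Z$ we have $K_*Z=K_*E[Z]$. The functor $K_*$ detects equivalences, preserves sums and filtered colimits, and has a K\"unneth isomorphism.

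We call $M$ \emph{free} if it is a sum of suspensions of $E$. By lifting a basis, one sees that this holds if and only if $\pi_*M\to K_*M$ is surjective. In that case $\pi_*M$ is torsion free and $K_*M=\pi_*M/\fm$. It follows that $K_*$ is symmetric monoidal on free modules, even when $p=2$. We call $M$ \emph{even} if $K_1M=0$. An even module is a sum of copies of $E$, by the usual induction along a regular sequence generating $\fm$ (see~\cite[Proposition~8.4]{HoS}). A space $Z$ is \emph{even} if $E[Z]$ is, that is, if $K(n)_*Z$ is concentrated in even degrees.

For an even commutative $E$-algebra $R$, there is a natural reduction map
\[\red\colon\pi_0\CAlg_E(R,E)\longrightarrow\Alg_k(K_0R,k).\]
Let $\bP(M)=\bigoplus_m(M^{\otimes m})_{h\Sigma_m}$ be the free commutative $E$-algebra on a module $M$.

\begin{theorem}\label{thm:input}
The algebra $\bP(E)=\bigoplus_mE[B\Sigma_m]$ has the following properties.
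\begin{enumerate}[(i)]
\item \textup{(Kashiwabara~\cite{Kas}, Strickland~\cite{Str})} It is even, and $K_0\bP(E)$ is a polynomial $k$-algebra.
\item \textup{(Burklund--Schlank--Yuan~\cite[Section~3]{BSY})} The reduction map
\[\pi_0E=\pi_0\CAlg_E(\bP(E),E)\longrightarrow\Alg_k(K_0\bP(E),k)\]
is a bijection.
\end{enumerate}
\end{theorem}

Part (ii), which was also found by Rezk, is formulated in~\cite{BSY} by saying that $\pi_0E$ is the cofree $\mathbb T$-algebra on the $\pi_0E$-algebra $k$. Here $\mathbb T$ is the monad of power operations from~\cite{Rez}. One obtains the form above by mapping in the free $\mathbb T$-algebra on one generator, whose reduction modulo $\fm$ is $K_0\bP(E)$.

If $M$ is even, then $\bP(M)$ is a coproduct of copies of $\bP(E)$, and $K_0\bP(M)$ is the corresponding tensor product. So both parts of the theorem hold for $\bP(M)$.

A module map $\varphi\colon R\to E$ out of a commutative $E$-algebra is an \emph{$H_\infty$ map} if it commutes up to homotopy with the structure maps $\bP(R)\to R$ and $\bP(E)\to E$. Such a map induces a $k$-algebra map $K_0R\to k$.

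\begin{lemma}\label{lem:Hinfty}
If $R$ is even, then an $H_\infty$ map $\varphi\colon R\to E$ is determined up to homotopy by $K_0(\varphi)$.
\end{lemma}
\begin{proof}
Let $z\in\pi_0R$ and let $\tilde z\colon\bP(E)\to R$ be the algebra map classified by $z$. As a module map, $\varphi\tilde z$ is homotopic to the algebra map classified by $\varphi(z)$. By Theorem~\ref{thm:input}(ii), the element $\varphi(z)$ is therefore determined by $K_0(\varphi)\circ K_0(\tilde z)$. Since $R$ is a sum of copies of $E$, these elements determine $\varphi$.
\end{proof}

\subsection{Group schemes associated with spectra}
Let $Y$ be a connective spectrum and let $t\ge0$. If $\Omega^\infty\Sigma^{2t}Y$ is even, we obtain a commutative affine group scheme
\[\bG_t(Y)=\Spec K_0(\Omega^\infty\Sigma^{2t}Y)\]
over $k$ whose group law is induced by the diagonal. Since $E[\Omega^\infty(-)]$ is left adjoint to $\gl$, the reduction map takes the form
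\[\red\colon\pi_{2t}\map(Y,\gl E)\longrightarrow\bG_t(Y)(k).\]
It is natural for all maps between such spectra $Y$. Applying naturality to the diagonal $Y\to Y\oplus Y$ shows that it is a group homomorphism.

\begin{lemma}\label{lem:suspension}
Let $Z$ be an even space, let $Y=\Sigma^\infty_+Z$, and let $t\ge0$.
\begin{enumerate}[(i)]
\item The space $\Omega^\infty\Sigma^{2t}Y$ is even, and $K_0(\Omega^\infty\Sigma^{2t}Y)$ is a localization of a polynomial algebra.
\item The map $\red\colon\pi_{2t}\map(Y,\gl E)\to\bG_t(Y)(k)$ is an isomorphism.
\item If $t\ge1$, then the Hopf algebra $K_0(\Omega^\infty\Sigma^{2t}Y)$ admits a connected grading.
\end{enumerate}
\end{lemma}
\begin{proof}
The algebra $E[\Omega^\infty Y]$ corepresents $R\mapsto\Map(Z,\GL R)$, while $\bP(E[Z])$ corepresents $R\mapsto\Map(Z,\Omega^\infty R)$. So the former arises from the latter by inverting the classes of the points of $Z$, and the same is true after applying $K_*$. An element of $\pi_0E$ is a unit if and only if its image in $k$ is. Hence Theorem~\ref{thm:input} gives (i) and (ii) for $t=0$.

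If $W$ is a connected based space, then $E[\Omega^\infty\Sigma^\infty W]$ corepresents
\[R\longmapsto\Map_*(W,\GL R)\simeq\Map_*(W,(\Omega^\infty R,1))\simeq\Map_*(W,(\Omega^\infty R,0)).\]
This gives an equivalence $E[\Omega^\infty\Sigma^\infty W]\simeq\bP(E\wedge W)$ that is natural in $W$. For $t\geq1$ we take $W=\Sigma^{2t}(Z_+)$ and obtain (i) and (ii) from Theorem~\ref{thm:input}. The diagonal of $\Sigma^\infty W$ is induced by the pinch map $W\to W\vee W$. By naturality, the coproduct therefore preserves the grading of $K_0\bP(E\wedge W)$ by symmetric powers. This proves~(iii).
\end{proof}

The grading in (iii) need not be preserved by stable maps between suspension spectra. We will only use it for one spectrum at a time.

\section{Group schemes of Witt type}\label{sec:witt}
We now turn to the algebraic part of the argument. In this section, a group scheme is a commutative affine group scheme over $k$, not necessarily of finite type.

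\subsection{Recollections}
Group schemes form an abelian category. We write $\bG^{(p)}$ for the Frobenius twist of $\bG$ and $V\colon\bG^{(p)}\to\bG$ for the Verschiebung. We denote the indecomposables of the Hopf algebra of $\bG$ by $Q(\bG)$ and its primitives by $P(\bG)=\Hom(\bG,\bG_a)$. The $p$-th power map makes $P(\bG)$, and also every commutative $k$-algebra, a left module over the twisted polynomial ring $k[F]$ with $Fa=a^pF$. Since $k$ is perfect, $k[F]$ is a left and right principal ideal domain. In particular, submodules of free modules are free and divisible modules are injective.

We use two standard facts from~\cite[IV, \S3]{DG}. First, a unipotent group scheme of finite type is annihilated by a power of $V$. Second, if $\bG$ is annihilated by $V$, then $\bG(R)=\Hom_{k[F]}(P(\bG),R)$ for every commutative $k$-algebra $R$.

\begin{definition}
A group scheme $\bG$ is of \emph{Witt type} if it is unipotent, its Verschiebung is a monomorphism, and $P(\bG)$ is a free $k[F]$-module.
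\end{definition}

\begin{lemma}\label{lem:graded}
If the Hopf algebra of $\bG$ is reduced and admits a connected grading, then $P(\bG)$ is a free $k[F]$-module.
\end{lemma}
\begin{proof}
The module $P=P(\bG)$ is concentrated in positive degrees, and $F$ is injective and multiplies degrees by $p$. Lift a homogeneous basis of $P/FP$ to $P$. The lifts generate $P$ by induction on the degree. A nontrivial relation among them could be divided by the largest possible power of $F$, and would then give a nontrivial relation in $P/FP$.
\end{proof}

\begin{lemma}\label{lem:tower}
Let $\bG$ be of Witt type and let $R$ be a commutative $k$-algebra. Then $\bG(R)$ is, naturally in $\bG$, the limit of a tower of surjections that starts with the zero group and has the kernels $\Hom_{k[F]}(P(\bG)^{(p^r)},R)$ for $r\ge0$.
\end{lemma}
\begin{proof}
Let $\bG/V^r$ be the cokernel of $V^r\colon\bG^{(p^r)}\to\bG$. The Hopf algebra of $\bG$ is the union of its finitely generated Hopf subalgebras, and each of them is annihilated by a power of $V$. Thus $\bG=\lim_r\bG/V^r$. As $V$ is a monomorphism, there are natural short exact sequences
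\[0\longrightarrow(\bG/V)^{(p^r)}\longrightarrow\bG/V^{r+1}\longrightarrow\bG/V^r\longrightarrow0.\]
We have $P(\bG/V)=P(\bG)$ because $V$ vanishes on $\bG_a$. So the left hand term has the asserted $R$-points. Since $P(\bG)$ is free, this term is a product of copies of $\bG_a$. A torsor under such a product over an affine scheme is trivial, by the exactness of the Amitsur complex of a faithfully flat ring map. Hence the sequences remain exact on $R$-points.
\end{proof}

For a cosimplicial group scheme $\bG^\bullet$, both $P(\bG^\bullet)$ and $Q(\bG^\bullet)$ are simplicial modules, and we view them as chain complexes.

\begin{proposition}\label{prop:bound}
Let $\bG^\bullet$ be a cosimplicial group scheme whose terms are of Witt type, and suppose that $H_sP(\bG^\bullet)=0$ for $s>d$.
\begin{enumerate}[(i)]
\item Both $H^s(\bG^\bullet(k))$ and $H_sQ(\bG^\bullet)$ vanish for $s>d+1$.
\item If $H_dP(\bG^\bullet)$ is a free $k[F]$-module, then both vanish for $s>d$.
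\item If $k$ is algebraically closed, then $H^s(\bG^\bullet(k))$ vanishes for $s>d$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $P_\bullet$ be a Frobenius twist of $P(\bG^\bullet)$. It is a complex of free $k[F]$-modules satisfying the same hypotheses as $P(\bG^\bullet)$. For every commutative $k$-algebra $R$ there are universal coefficient sequences
\[0\to\Ext^1_{k[F]}(H_{s-1}P_\bullet,R)\to H^s\Hom_{k[F]}(P_\bullet,R)\to\Hom_{k[F]}(H_sP_\bullet,R)\to0.\]
The middle term vanishes for $s>d+1$. It also vanishes for $s=d+1$ if $H_dP_\bullet$ is free or if $R$ is a divisible $k[F]$-module. The latter is the case when $R=k$ is algebraically closed, because nonzero additive polynomials are then surjective. By Lemma~\ref{lem:tower}, the groups $H^s(\bG^\bullet(R))$ vanish in the same range.

Taking $R=k$ gives the assertions about $\bG^\bullet(k)$. For the dual numbers $R=k[\epsilon]$ there is a natural splitting $\bG(R)=\bG(k)\oplus\Hom_k(Q(\bG),k)$, which gives the assertions about $Q(\bG^\bullet)$.
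\end{proof}

\section{Double deloopings}\label{sec:deloop}
Proposition~\ref{prop:bound} passes from primitives to indecomposables. In this section we use topology to pass from the indecomposables of $\bG_t(Y)$ to the primitives of $\bG_{t+1}(Y)$. The calculation follows a familiar pattern for the bar spectral sequence, as in the work of Ravenel and Wilson~\cite{RW}. For spheres it amounts to the suspension isomorphism between indecomposable and additive power operations that appears in Rezk's work~\cite{Rez}.

\begin{proposition}\label{prop:deloop}
Let $Y$ be a connective spectrum such that $\Omega^\infty Y$ is even and $K_0(\Omega^\infty Y)$ is a localization of a polynomial algebra. Then $\Omega^\infty\Sigma^2Y$ is even, the group scheme $\bG_1(Y)$ is unipotent, and its Verschiebung is a monomorphism. Moreover, the double homology suspension induces a natural isomorphism of $k$-vector spaces
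\[Q(\bG_0(Y))\xrightarrow{\ \cong\ }P(\bG_1(Y)).\]
\end{proposition}
\begin{proof}
We write $B_i=\Omega^\infty\Sigma^iY$ and $Q=Q(\bG_0(Y))$. The bar spectral sequence
\[\Tor^{K_*B_0}(K_*,K_*)\Longrightarrow K_*B_1\]
is multiplicative. By the hypothesis on $K_0B_0$, its $E^2$-term is the exterior algebra on a copy of $Q$ in filtration one. These generators cannot support differentials, so the spectral sequence collapses, and $K_*B_1$ is generated as an algebra by the suspensions of the classes in $Q$. They lift to $\pi_1E[B_1]$ because $E[B_0]$ is free. Hence $\pi_*E[B_1]\to K_*B_1$ is surjective and $E[B_1]$ is free. The ring $\pi_*E[B_1]$ is then graded commutative and torsion free, so its odd classes square to zero, also when $p=2$. We obtain an algebra map $K_*\otimes_k\Lambda(Q)\to K_*B_1$ with $Q$ in degree one. It is an isomorphism since it is so on associated graded objects.

Next we consider the bar spectral sequence
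\[\Tor^{K_*B_1}(K_*,K_*)\Longrightarrow K_*B_2\]
as a spectral sequence of coalgebras. Its $E^2$-term is $K_*\otimes_kD(Q)$, where $D(Q)$ is the divided power coalgebra with $D_s(Q)=(Q^{\otimes s})^{\Sigma_s}$ in filtration $s$ and total degree $2s$. So it collapses and $B_2$ is even. The coalgebra $C=K_0B_2$ acquires an exhaustive coalgebra filtration $k=C_0\subset C_1\subset\cdots$ with associated graded coalgebra $D(Q)$. In particular $C$ is connected, which means that $\bG_1(Y)$ is unipotent.

The double suspension identifies $Q$ with the kernel of the counit on $C_1$, and its image consists of primitives. Conversely, the leading term of a primitive of $C$ is a primitive of $D(Q)$ and so lies in $D_1(Q)$. This proves $Q\cong P(\bG_1(Y))$.

It remains to show that the map $v\colon C\to C^{(p)}$ defining the Verschiebung is surjective. Since $k$ is perfect, every linear form on $C^{(p)}$ is the twist $\lambda^{(p)}$ of a linear form $\lambda$ on $C$, and $\lambda^{(p)}\circ v$ is the $p$-th power of $\lambda$ in the dual algebra of $C$. So we have to see that $\lambda\ne0$ implies $\lambda^p\ne0$. Let $s$ be minimal with $\lambda(C_s)\neq0$. The induced form on $D_s(Q)$ is nonzero on $D_s(Q')$ for some finite dimensional subspace $Q'\subset Q$. The graded dual of $D(Q')$ is a polynomial ring. The form $\lambda^p$ vanishes on $C_{ps-1}$, and it induces on $D_{ps}(Q')$ the $p$-th power of a nonzero polynomial. Thus $\lambda^p\neq0$.
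\end{proof}

\begin{corollary}\label{cor:witt}
Let $Y=\Sigma^\infty_+Z$ for an even space $Z$, and let $t\ge1$. Then $\bG_t(Y)$ is of Witt type, and there is an isomorphism $P(\bG_t(Y))\cong Q(\bG_{t-1}(Y))$ that is natural for all stable maps between such spectra.
\end{corollary}
\begin{proof}
By Lemma~\ref{lem:suspension}(i), Proposition~\ref{prop:deloop} applies to $\Sigma^{2t-2}Y$. The module $P(\bG_t(Y))$ is free by Lemmas~\ref{lem:suspension} and~\ref{lem:graded}.
\end{proof}

\section{The vanishing line}\label{sec:vanishing}
We now combine the previous two sections. Throughout, $X$ is a connective spectrum such that $B=\Omega^\infty X$ is even. The obstruction theory we use is a version for Thom spectra of the standard one based on free resolutions, compare~\cite{GH,JN}.

\begin{construction}\label{constr:resolution}
The functor $\Omega^\infty$ from connective spectra to spaces is monadic. Hence the simplicial spectrum given by
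\[Y_s=(\Sigma^\infty_+\Omega^\infty)^{s+1}X\]
has colimit $X$, and the augmented simplicial space $\Omega^\infty Y_\bullet\to B$ is split. We have $Y_s=\Sigma^\infty_+Z_s$ with $Z_0=B$ and $Z_{s+1}=\Omega^\infty Y_s$. All $Z_s$ are even by Lemma~\ref{lem:suspension}. We define a cosimplicial spectrum and cosimplicial abelian groups by
\[L^\bullet=\tau_{\ge1}\map(Y_\bullet,\gl E)\qquad\text{and}\qquad A_t^\bullet=\pi_{2t}L^\bullet\quad(t\ge1).\]
For $i\ge1$ we have $\pi_iL^s\cong E^{-i}(Z_s)$, so the odd homotopy groups of $L^s$ vanish.
\end{construction}

\begin{theorem}\label{thm:vanishing}
Let $t\ge1$. The group $H^s(A_t^\bullet)$ vanishes
\begin{enumerate}[(i)]
\item for $s>t+1$ in general,
\item for $s>t$ if $K_0B$ is reduced or $k$ is algebraically closed, and
\item for $s>t-1$ if $X=\ku$ or $X=\bu$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\bG_t^\bullet=\bG_t(Y_\bullet)$. By Lemma~\ref{lem:suspension} and Corollary~\ref{cor:witt}, for $t\ge1$ this cosimplicial group scheme has terms of Witt type, and
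\[A_t^\bullet\cong\bG_t^\bullet(k)\qquad\text{and}\qquad P(\bG_t^\bullet)\cong Q(\bG_{t-1}^\bullet).\]
Let $d_t\in\{0,1,\dots,\infty\}$ be minimal such that $H_sP(\bG_t^\bullet)=0$ for $s>d_t$. Proposition~\ref{prop:bound}(i) shows that
\[d_{t+1}\le d_t+1\qquad\text{and}\qquad H^s(A_t^\bullet)=0\ \text{ for }s>d_t+1.\]

To start the induction, we note that $K_0(\Omega^\infty Y_\bullet)\to K_0B$ is a simplicial resolution of $k$-algebras, since it is split as a simplicial vector space. Its terms are localizations of polynomial algebras. So $Q(\bG_0^\bullet)$ computes the derived fiber of the cotangent complex of $K_0B$ over $k$ at the augmentation. Now $K_0B$ is the filtered union of its finitely generated Hopf subalgebras. Group schemes of finite type over the perfect field $k$ are local complete intersections, and the reduced ones are smooth. As the cotangent complex commutes with filtered colimits, we get $d_1\le1$ in general and $d_1=0$ if $K_0B$ is reduced. Therefore $d_t\le t$ in general and $d_t\le t-1$ in the reduced case. This proves (i) and the first case of (ii). The second case of (ii) follows from $d_t\le t$ and Proposition~\ref{prop:bound}(iii).

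In the situation of (iii), the ring $K_0B$ is $k[b_0^{\pm1},b_1,\dots]$ or $k[b_1,b_2,\dots]$. So $d_1=0$, and Proposition~\ref{prop:deloop} applies to $X$ itself. By naturality of the double suspension, the $k[F]$-linear map
\[H_0P(\bG_1^\bullet)\longrightarrow P(\bG_1(X))\]
corresponds to $H_0Q(\bG_0^\bullet)\to Q(\bG_0(X))$ and is thus an isomorphism. By Bott periodicity, $\Omega^\infty\Sigma^2X$ is $\BU$ or $\BSU$. The Hopf algebra $K_0\BU=k[b_1,b_2,\dots]$ has the coproduct $b_i\mapsto\sum_jb_j\otimes b_{i-j}$ with $b_0=1$, so its primitives are free over $k[F]$ by Lemma~\ref{lem:graded}. Since $\BSU$ is a retract of the space $\BU$, the map of Hopf algebras $K_0\BSU\to K_0\BU$ is injective, and the primitives of $K_0\BSU$ are free as well. Proposition~\ref{prop:bound}(ii) now gives $H^s(A_1^\bullet)=0$ for $s>0$ and $d_2=0$. Hence $d_t\le t-2$ for $t\ge2$, and (iii) follows.
\end{proof}

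\begin{corollary}\label{cor:connective}
In the three cases of Theorem~\ref{thm:vanishing}, the spectrum $\Tot L^\bullet$ is $0$-connective, $1$-connective, and $2$-connective, respectively.
\end{corollary}
\begin{proof}
The Postnikov towers of the $L^s$ exhibit $\Tot L^\bullet$ as the limit of a tower with layers $\Tot\Sigma^{2t}HA_t^\bullet$ for $t\geq1$. The $i$-th homotopy group of this layer is $H^{2t-i}(A_t^\bullet)$. So the layer is $(t-1)$-connective, $t$-connective, and $(t+1)$-connective, respectively.
\end{proof}

\subsection{Spaces of orientations}
For a map $f\colon X\to\pic(E)$, let $\Ori(f)$ be the space of its nullhomotopies. The universal property of Thom spectra~\cite{ABGHR,ACB} gives a natural equivalence
\[\Ori(f)\simeq\CAlg_E(Mf,E).\]
The loop space $\Omega\Map(X,\pic(E))=\Map(X,\gl E)$ acts naturally on $\Ori(f)$, and $\Ori(f)$ is a torsor for this action if it is not empty.

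\begin{lemma}\label{lem:torsor}
Let $L$ be a diagram of connective spectra and let $\cO$ be a diagram of spaces with an action of $\Omega^\infty L$ that is objectwise a nonempty torsor. If $\lim L$ is connective, then $\lim\cO\simeq\Omega^\infty\lim L$. In particular, $\lim\cO$ is not empty.
\end{lemma}
\begin{proof}
The homotopy orbits of the action form the terminal diagram. So the action is classified by a point of $\lim\Omega^\infty\Sigma L$, and $\lim\cO$ is the space of paths from this point to the base point. The space $\lim\Omega^\infty\Sigma L=\Omega^\infty\Sigma\lim L$ is connected by assumption.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $f_s\colon Y_s\to\pic(E)$ be the restriction of $f$, so that $\Ori(f)\simeq\Tot\Ori(f_\bullet)$. Each $f_s$ is nullhomotopic because its adjoint $Z_s\to\Pic(E)$ factors through $\Omega^\infty f$. Thus $Mf_s\simeq E[\Omega^\infty Y_s]$ as commutative algebras. By Lemma~\ref{lem:suspension}, reduction is an isomorphism of cosimplicial sets
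\[\pi_0\Ori(f_\bullet)\cong\Alg_k(K_0Mf_\bullet,k).\]
The splitting of $\Omega^\infty Y_\bullet\to B$ is a splitting over $B$, so it induces one of the augmented simplicial module $Mf_\bullet\to Mf$. Therefore $K_0Mf$ is the coequalizer of $K_0Mf_1\rightrightarrows K_0Mf_0$ in vector spaces, and hence in $k$-algebras. This identifies the canonical map $\Ori(f)\to\lim_\Delta\pi_0\Ori(f_\bullet)$ with the reduction map to $\Alg_k(K_0Mf,k)$.

An element $\varphi$ of the latter set picks out a component $\cO_\varphi^s\subset\Ori(f_s)$ for every $s$, and the fiber of the reduction map over $\varphi$ is $\Tot\cO_\varphi^\bullet$. The cosimplicial space $\cO_\varphi^\bullet$ is objectwise a nonempty torsor under $\Omega^\infty L^\bullet$. By Corollary~\ref{cor:connective} and Lemma~\ref{lem:torsor},
\[\Tot\cO_\varphi^\bullet\simeq\Omega^\infty\Tot L^\bullet.\]
This space is not empty, and it is connected if $K_0B$ is reduced or $k$ is algebraically closed.

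Finally, given an $H_\infty$ map $Mf\to E$, we have shown that there is an $E_\infty$ map with the same reduction. The two are homotopic as module maps by Lemma~\ref{lem:Hinfty}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complex} and Corollary~\ref{cor:twists}]
Let $X$ be $\ku$ or $\bu$ and let $f$ be the composite of the $J$-homomorphism $X\to\pic(\bS)$ with $\pic(\bS)\to\pic(E)$. Then $\Ori(f)$ is $\CAlg(\MUP,E)$ or $\CAlg(\MU,E)$. The map $\Omega^\infty f$ is nullhomotopic because $E$ is complex orientable and $2$-periodic. The $k$-algebra maps $K_0Mf\to k$ are the coordinates, respectively the normalized coordinates, on $\Gamma$. Since $K_0B$ is reduced, Theorem~\ref{thm:general} gives the two bijections and the existence of $E_\infty$ refinements. A refinement is unique because its reduction is prescribed. Each component of $\Ori(f)$ is equivalent to $\Omega^\infty\Tot L^\bullet$, which is simply connected by Corollary~\ref{cor:connective}.

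For the corollary, we apply Theorem~\ref{thm:general} to the zero map on the connective spectrum with underlying space $\Omega B$.
\end{proof}

\begin{example}
By~\cite{AHS01}, the space $\BU\langle6\rangle$ is even, and the $k$-algebra maps $K_0\MU\langle6\rangle\to k$ are the cubical structures on the ideal sheaf of the origin of $\Gamma$. So at every height, each cubical structure is induced by an $E_\infty$ map $\MU\langle6\rangle\to E$.
\end{example}

\begin{remark}\label{rem:sharp}
The map in Theorem~\ref{thm:general} is not always injective. Let $p$ be odd, $n\ge2$, and $k$ finite, and consider the zero map on $X=\Sigma^nH\bZ$. By~\cite{RW}, the spaces $K(\bZ,n)$ and $K(\bZ,n+1)$ are even, and the groups of $\bar k$-points of their Hopf algebras are $0$ and $\bZ_p$. By the theorem, the space of orientations over $\bar k$ is connected with fundamental group $\bZ_p$, in agreement with the calculation of strict units in~\cite{BSY}. The space of orientations over $k$ consists of the homotopy fixed points of the $\bZ$-action by Frobenius. So its components are the coinvariants of this action on $\bZ_p$. They are nonzero after replacing $k$ by its extension of degree $p-1$, whereas the target of the reduction map is a point.
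\end{remark}

\section{Equivariant orientations}\label{sec:equivariant}
The group $\Aut(k,\Gamma)$ acts on $E$ through $E_\infty$ maps~\cite{GH}, and the constructions of Section~\ref{sec:vanishing} are natural in $E$, $X$, and $f$. In this section we analyze the resulting homotopy fixed points. From now on, $X$ is $\ku$ or $\bu$, and $f\colon X\to\pic(E)$ is induced by the $J$-homomorphism.

\subsection{Tame actions}
Let $G$ be as in Theorem~\ref{thm:tame}. Then every $k$-vector space with a semilinear $G$-action has vanishing higher cohomology. This holds for the kernel of $G\to\Aut(k)$ since its order is prime to $p$, and for the quotient by Galois descent.

\begin{proof}[Proof of Theorem~\ref{thm:tame}]
The normalized coordinates form a torsor under the semilinear representation $I^2\otimes\omega^{-1}$, so there is an invariant one. Let $G$ act trivially on $X=\bu$, and let $\varphi$ be any invariant normalized coordinate. The fiber of $\CAlg(\MU,E^{hG})=\Ori(f)^{hG}$ over $\varphi$ is $(\Tot\cO_\varphi^\bullet)^{hG}$. By Lemma~\ref{lem:torsor} for diagrams on $\Delta\times BG$, it suffices to show that $(\Tot L^\bullet)^{hG}$ is $1$-connective. As in Corollary~\ref{cor:connective}, this follows if the hypercohomology of $G$ with coefficients in $A_t^\bullet$ vanishes above degree $t$.

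The group $G$ acts semilinearly on $\bG_t^\bullet$, and it preserves the tower of Lemma~\ref{lem:tower}. So we may replace $A_t^\bullet$ by $\Hom_{k[F]}(P_\bullet,k)$, where $P_\bullet$ is a Frobenius twist of $P(\bG_t^\bullet)$. Since the terms of $P_\bullet$ are free over $k[F]$, there is an equivariant short exact sequence
\[0\longrightarrow\Hom_{k[F]}(P_\bullet,k)\longrightarrow\Hom_k(P_\bullet,k)\longrightarrow\Hom_k(P_\bullet^{(p)},k)\longrightarrow0,\]
in which a linear form $\lambda$ is sent to the $p$-linear form $x\mapsto\lambda(Fx)-\lambda(x)^p$. The last two complexes consist of semilinear representations. Their cohomology vanishes above degree $t-1$, because $d_t\le t-1$ in the proof of Theorem~\ref{thm:vanishing}. The same is then true for their hypercohomology, and the long exact sequence gives the claim.
\end{proof}

\subsection{Real-free modules}
For the rest of the paper let $p=2$. We let $C_2$ act on $E$ by the formal inverse and on $X$ by complex conjugation. A complex vector space and its conjugate have the same underlying real vector space, so the $J$-homomorphism is equivariant for the trivial action on $\pic(\bS)$. The resulting Thom spectra with $C_2$-action are $\MUP_\bR$ and $\MU_\bR$. Thus $f$ is equivariant, and $\Ori(f)^{hC_2}$ is the space of equivariant $E_\infty$ maps that we want to determine.

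\begin{theorem}[Hahn--Shi~\cite{HaS}]\label{thm:HS}
The $C_2$-spectrum $E$ is Real oriented, and the forgetful maps $\pi_{t\rho}^{C_2}E\to\pi_{2t}E$ are isomorphisms for all $t\in\bZ$.
\end{theorem}

The second statement is part of the assertion that $E$ is strongly even in the sense of~\cite{HM}. It is read off from the homotopy fixed point spectral sequence, which has the same form for all $(k,\Gamma)$. In particular, $u$ lifts to an equivariant equivalence $\Sigma^\rho E\simeq E$.

We call an $E$-module $M$ with semilinear $C_2$-action \emph{Real-free} if it is equivariantly a sum of copies of $E$. By Theorem~\ref{thm:HS} and by lifting a basis, this holds if and only if $M$ is even and $\pi_0(M^{hC_2})\to K_0M$ is surjective. If $M$ is an even commutative algebra, then the image of this map is a $k$-subalgebra. It contains the inverse of each of its elements that is a unit in $K_0M$, because multiplication by a lift of such an element is an equivariant equivalence of $M$.

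\begin{lemma}\label{lem:realfree}
If $M$ is Real-free, then so is $\bP(M)$.
\end{lemma}
\begin{proof}
Real-free modules are closed under sums and tensor products. So it suffices to treat $E[B\Sigma_m]$, where $C_2$ acts trivially on $B\Sigma_m$. The module $E^0(B\Sigma_2)$ has a finite basis consisting of powers of the Euler class of the complexified sign representation. This class is pulled back from the Real orientation along the equivariant map $\bR P^\infty\to\bC P^\infty$. Hence $\map(\Sigma^\infty_+B\Sig_2,E)$ is Real-free of finite rank, and so is its dual $E[B\Sigma_2]$.

If $N$ is Real-free, then $(N\otimes N)_{h\Sigma_2}$ is a sum of copies of $E$ and $E[B\Sigma_2]$ and is again Real-free. A Sylow $2$-subgroup $S\subset\Sigma_m$ is a product of iterated wreath products of $\Sigma_2$. Thus $E[BS]$ is Real-free. The map $K_*BS\to K_*B\Sigma_m$ is surjective by the transfer, so $E[B\Sigma_m]$ is Real-free as well.
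\end{proof}

\begin{lemma}\label{lem:thomfree}
For all $s\ge0$, both $E[Z_s]$ and the Thom module $T_s$ of the composite $Z_s\to B\to\Pic(E)$ are Real-free.
\end{lemma}
\begin{proof}
We treat $T_s$. The argument for $E[Z_s]$ is the same, with the zero map in place of $f$. Consider the equivariant map $\bC P^\infty\to B$ that classifies the canonical Real line bundle, reduced to rank zero if $X=\bu$. Since $E$ is Real oriented, the Thom module over $\bC P^\infty$ is a sum of modules $\Sigma^{i\rho}E\simeq E$ (see~\cite[Section~2]{HK}). Its image generates the algebra $K_0T_0$, after inverting one element if $X=\ku$. So $T_0$ is Real-free.

The unit $Z_s\to\Omega^\infty\Sigma^\infty_+Z_s=Z_{s+1}$ is an equivariant map over $B$, so it induces an equivariant map of commutative algebras $\bP(T_s)\to T_{s+1}=Mf_s$. A nonequivariant nullhomotopy of $f_s$ identifies this map with the localization in the proof of Lemma~\ref{lem:suspension}. Hence $K_0T_{s+1}$ is a localization of $K_0\bP(T_s)$, and the claim follows by induction from Lemma~\ref{lem:realfree}.
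\end{proof}

\subsection{Slices}
We will replace the Postnikov tower of $L^\bullet$ by its slice tower~\cite{HHR,HM}. The special case we need is well known, and we include the short argument. For a genuine $C_2$-spectrum $N$ we set
\[W_tN=\Sigma^{t\rho}\tau_{\ge0}\Sigma^{-t\rho}N.\]
Since $\Sigma^\rho$ preserves connective spectra, these form a functorial tower with maps $W_{t+1}N\to W_tN$. The sphere $S^{t\rho}$ has one fixed cell of dimension $t$ and one free cell in each dimension $t+1,\dots,2t$. In particular, $(W_tN)^{C_2}$ is $t$-connective for $t\geq0$.

\begin{lemma}\label{lem:slices}
If the odd homotopy groups of the underlying spectrum of $N$ vanish, then $W_tN/W_{t+1}N\simeq\Sigma^{t\rho}H\underline\pi_{t\rho}N$ naturally in $N$.
\end{lemma}
\begin{proof}
We may assume $t=0$ and have to show that $W_1N\simeq\tau_{\ge1}N$. The underlying spectrum of $\tau_{\ge1}N$ is $2$-connective, and its geometric fixed points are $1$-connective. Hence $\Sigma^{-\rho}\tau_{\ge1}N$ is connective. Since $S^\rho$ has only cells of positive dimension, the homotopy Mackey functors of $\Sigma^{-\rho}\tau_{\le0}N$ vanish in nonnegative degrees. So $\Sigma^{-\rho}\tau_{\ge1}N$ is the connective cover of $\Sigma^{-\rho}N$.
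\end{proof}

\begin{proposition}\label{prop:realconnective}
The spectrum $\Tot\tau_{\ge0}\bigl((L^\bullet)^{hC_2}\bigr)$ is $1$-connective.
\end{proposition}
\begin{proof}
Let $N^s$ be the cofree genuine $C_2$-spectrum associated with $L^s$, so that $\tau_{\ge0}((L^s)^{hC_2})=(W_0N^s)^{C_2}$. For $t\ge0$, the Mackey functor $\underline\pi_{t\rho}N^s$ can be computed from based maps $S^{t\rho}\to\Omega^\infty L^s$. The target is the unit component of $\Map(Z_s,\Omega^\infty E)$. By translation and Lemma~\ref{lem:thomfree}, it is equivariantly equivalent to the zero component of a product of copies of $\Omega^\infty E$. So Theorem~\ref{thm:HS} shows that $\underline\pi_0N^s=0$ and that the restriction map of $\underline\pi_{t\rho}N^s$ is an isomorphism for $t\ge1$. Consequently, $\underline\pi_{t\rho}N^\bullet$ is the cosimplicial constant Mackey functor $\underline A_t^\bullet$ on $A_t^\bullet$.

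Since $(W_tN^s)^{C_2}$ is $t$-connective, $(W_0N^s)^{C_2}$ is the limit of the spectra $(W_0N^s/W_tN^s)^{C_2}$. By Lemma~\ref{lem:slices}, the spectrum in the proposition is therefore the limit of a tower with layers
\[\Tot\bigl(\Sigma^{t\rho}H\underline A_t^\bullet\bigr)^{C_2},\qquad t\ge1.\]
The cells of $S^{t\rho}$ give this layer a finite filtration with subquotients $\Tot\Sigma^jHA_t^\bullet$ for $t\le j\le2t$. By Theorem~\ref{thm:vanishing}(iii), such a subquotient is $(j-t+1)$-connective. Hence all layers are $1$-connective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
Let $\varphi\in\Alg_k(K_0Mf,k)$. The space $\Ori(f_s)$ is the space of Thom classes over $Z_s$, so it is equivariantly a union of components of the space of $E$-module maps $T_s\to E$. By Lemma~\ref{lem:thomfree}, the latter is a product of copies of $\Omega^\infty E$. By Theorem~\ref{thm:HS}, each of its components contains a homotopy fixed point. Thus $\cO_\varphi^\bullet$ is invariant under $C_2$, and every $(\cO_\varphi^s)^{hC_2}$ is nonempty.

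Homotopy fixed points preserve products, so $(\cO_\varphi^\bullet)^{hC_2}$ is objectwise a nonempty torsor under $\Omega^\infty\tau_{\ge0}((L^\bullet)^{hC_2})$. By Proposition~\ref{prop:realconnective} and Lemma~\ref{lem:torsor}, the space
\[(\Tot\cO_\varphi^\bullet)^{hC_2}\simeq\Tot\bigl((\cO_\varphi^\bullet)^{hC_2}\bigr)\]
is nonempty and connected. By Theorem~\ref{thm:complex}, the spaces $\Tot\cO_\varphi^\bullet$ are the components of $\Ori(f)$. Hence $\pi_0(\Ori(f)^{hC_2})\to\pi_0\Ori(f)$ is a bijection.
\end{proof}

\end{document}
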